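# Conformal invariance of the critical loop O(n) model for n = 2cos(π/h)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interface of the loop O(n) model on the hexagonal lattice, at Nienhuis' critical point, converges to SLE(4h/(h+1)) when n = 2cos(π/h), h = 4, 5, …, and to SLE(4) when n = 2. The first case lies in the conjectured universality class of the tricritical Ising model. The main step is to show that Smirnov's parafermionic observable, which satisfies only half of the discrete Cauchy–Riemann equations, has a holomorphic scaling limit. The other half comes from reflection positivity.

## 1. Introduction

A planar lattice model at a continuous phase transition is expected to become conformally invariant at large scales. Schramm [21] showed that its interfaces must then converge to the curves SLE(κ). Smirnov [23] proposed to prove this for two families: the random cluster models, with κ ≥ 4, and the critical loop O(n) models of Nienhuis [19], with κ ≤ 4.

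Much is now known about the first family. Percolation on the triangular lattice [22] and the spanning tree [18] came first. For the FK Ising model, convergence was proved for the observable [24], for one interface [3], and, by Kemppainen and Smirnov, for all loops [17]. Following the Gaussian limit of the six-vertex model [7], recent preprints treat all cluster weights 1 ≤ q ≤ 4 [1, 10, 20].

For the second family, convergence is known at the Ising point n = 1 [3, 4]. For other n there is a parafermionic observable. It gives the connective constant of the hexagonal lattice [8] and the existence of macroscopic loops for n ∈ [1,2] [6]. But its discrete contour integrals vanish without its being discrete holomorphic, and this has prevented the identification of its limit. We remove this obstacle for an infinite sequence of loop weights.

### 1.1. The main theorem

Let 𝕋 be the triangular lattice with sites ℤ + ωℤ, where ω = e^{iπ/3}. A *discrete domain* D is a simply connected union of its triangles. A *loop configuration* places in each triangle either nothing or one arc joining the midpoints of two sides at right angles, in such a way that the arcs form loops. Its weight is $x^{\#\text{arcs}}n^{\#\text{loops}}$, and Z(D) is the total weight.

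For boundary edges a and b, let Z(D;a,b) be the total weight of configurations that also contain a path γ from a to b. We call γ the *interface* and say that there are *legs* at a and b. Throughout, h ∈ {4,5,…} ∪ {∞} and

$$n=2\cos\frac\pi h,\qquad x=\frac1{\sqrt{2+\sqrt{2-n}}},\qquad \sigma=\frac14+\frac3{4h}<\frac12,\qquad \kappa=\frac6{1+2\sigma}=\frac{4}{1+1/h}.$$

**Theorem 1.1.** *Let Ω be a bounded Jordan domain with distinct boundary points a and b. Let Ω_δ be discrete domains of δ𝕋 whose boundaries, with marked edges a_δ and b_δ, converge uniformly as marked curves to that of Ω. Then the interface converges in law to chordal SLE(κ) in Ω from a to b, in the uniform metric on curves modulo reparametrization.*

This proves the conjecture of [14, 23] for these n. The first values are κ = 16/5, 10/3 and 24/7. We do not treat other n, the dense phase, or the full loop ensemble. The restriction on n comes from Jones' positivity theorem [13].

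### 1.2. On the structure of the proof

Section 2 realizes the flux of the observable through a segment of length N as an operator of norm O(N^{1−σ}). Section 3 turns this into compactness, using the crossing estimates of [6].

Section 4 works in the whole plane. Reflection positivity and one rotation by 60° show that the antiholomorphic part of the observable is O(N^{−1/2}), while the observable has order exactly N^{−σ}. Section 5 transfers holomorphicity to polygons and solves the boundary value problem. Section 6 reaches rough domains by monotonicity and identifies the curve.

Several ideas come from earlier work.

- Parafermions were described as ends of braided lines in [2, 9, 12].
- That braiding can force a smeared field to be bounded is familiar from conformal field theory; compare [25].
- Joint spectral measures of transfer matrices and shifts are central in [7], where full rotation invariance is an input.
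- As we recall, reflection positivity has been combined with the rotations of 𝕋 in OpenAI preprints on Lipschitz height functions, which concern n = 2. We claim no priority for that general idea.

No result from the 2026 preprints is used in the proofs.

Constants c, C and those in ≲ and ≍ may depend on h and on the fixed macroscopic geometry. Until Section 6 the mesh is 1, and domains are scaled by N → ∞.

## 2. The parafermionic observable and its scaling limit

### 2.1. The discrete observable

For an edge e of D, set

$$F(e)=\frac1{Z(D)}\sum x^{\#\text{arcs}}\,n^{\#\text{loops}}\,e^{-i\sigma W}.$$

The sum runs over configurations with a path from a to the midpoint of e, and W is the total turning of that path. Write dz(e) for the vector of an oriented edge. By Lemma 2.2 below, F dz has a primitive H on the sites. We extend H affinely to the triangles.

A *polygon* is a closed disc P immersed in the plane, with finitely many horizontal and vertical sides and with angles π/2 or 3π/2. It may overlap itself. Mark a point a inside a horizontal side, and call a and the corners *special*. A *cut* is a maximal horizontal or vertical segment in the interior. It is *regular* if neither end is special. The polygon is *generic* if no cut has two special ends.

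Let P_N be NP, with its sides moved by o(N) onto rows Im z ∈ √3ℤ and vertical zigzags. Let H_N(z) be the value of H at the point of ℤ + i√3ℤ nearest to Nz.

**Theorem 2.1.** *Let P be generic, and let φ map it conformally onto the upper half-plane with φ(a) = ∞. Let b and b′ be non-special points of horizontal sides. Then Z(P_N;a,b) ≍ N^{−2σ}Z(P_N), and*

$$\frac{H_N(z)}{N F(b)}\to\int^z\Big(\frac{\varphi'}{\varphi'(b)}\Big)^{\sigma},\qquad \frac{Z(P_N;a,b')}{Z(P_N;a,b)}\to\Big|\frac{\varphi'(b')}{\varphi'(b)}\Big|^{\sigma}.$$

*The first limit is locally uniform, modulo additive constants.*

The proof is completed in Section 5.

### 2.2. Tails

We expand diagrams with crossings into planar diagrams by Kauffman's rule [15], with parameter A = (ie^{iπ/2h})^{±1}. A loop is then worth −A² − A^{−2} = n. The second and third Reidemeister moves change nothing, and a curl is worth e^{±2πiσ}. Choose the sign in A so that a counterclockwise curl whose later passage is on top is worth e^{−2πiσ}.

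To *insert* ψ(e), sum over configurations in which a strand ends at the midpoint of e, and prolong that strand smoothly by a *tail*. The tail passes over the configuration and over its own past, and ends at a prescribed point in a prescribed direction. Finally multiply by e^{iστ}, where τ is the total turning of the tail.

This factor cancels curls, so the route of the tail is irrelevant as long as it avoids other tails. A leg also receives a tail, which starts behind the boundary. In a correlation function, tails are joined in pairs. Applying the invariance to a strand and its tail together shows that the correlation of ψ(e) with a leg at a is a constant multiple of F(e). By definition,

$$\text{turning a junction of two tails by }\alpha\text{ multiplies the correlation by }e^{2i\sigma\alpha}.\tag{2.1}$$

The next lemma is the relation of [8, 23] in local form.

**Lemma 2.2.** *Around any triangle, Σ dz(e)ψ(e) = 0 as a combination of diagrams.*

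*Proof.* One or three strands reach the triangle from outside. A single strand stops, turns left or turns right. The sum is then proportional to 1 − 2x cos((1−σ)π/3) = 0.

With three strands, the sum lies in the span of the two planar pairings of the strands and the tail. Since n² ≠ 1, it suffices to close the sum with each pairing. The strand joined to the tail then either stops beside a closed loop, or runs around that loop in one of two directions. The result is proportional to n + 2cos(4(1−σ)π/3) = 0. ∎

### 2.3. Reflection positivity

A *mirror of the first kind* is a lattice line of 𝕋. A *mirror of the second kind* is a line through a site, perpendicular to a lattice line.

Consider a planar graph, possibly with holes, which agrees with 𝕋 where it meets a mirror. Bring all free tails on one side perpendicularly to the mirror. That side then defines a linear combination X of planar pairings. Let ⟨X,X′⟩ be the weight obtained by gluing X′ to the reflection of X, with conjugated coefficients. Reflection sends ψ(e) to ψ at the reflected edge. We identify the two sides by reflection.

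**Lemma 2.3.** *This Hermitian form is non-negative for both kinds of mirror.*

*Proof.* For the first kind, it is the form $n^{\#\text{loops}}$ on planar pairings, with different sets of occupied edges orthogonal. This form is non-negative for n = 2cos(π/h) and for n = 2, by [13].

A mirror of the second kind is covered by rhombi, each with two left and two right sides. Summing over the arcs in a rhombus gives an operator B from left to right. It acts by

$$\begin{pmatrix}x&x^2\\x^2&x\end{pmatrix}\quad\text{on one strand,}\qquad\begin{pmatrix}1&x^2\sqrt n\\x^2\sqrt n&x^2\end{pmatrix}\quad\text{on the empty state and the normalized cup,}$$

and by x² on the remaining two-strand states. Since x < 1 and nx² ≤ 1, we have B ≥ 0. Inserting B^{1/2} on both sides reduces the claim to the first case. ∎

The adjoint of a tangle is its reflection. Hence braiding is unitary, and joining two tails has norm √n. We reroute and join tails inside norm estimates without further comment.

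### 2.4. The flux is a bounded operator

**Lemma 2.4.** *Let ν be a finite positive measure on (−π,π] with ∫e^{ikp}dν ∈ e^{iπσ}ℝ for all k ≥ 1. Put y = tan(p/2) and k_t(y) = −Im (y+it)^{−2σ} ≥ 0. Then, for t > 0,*

$$\int k_t\,d\nu=\sin(\pi\sigma)(1+t)^{-2\sigma}|\nu|.\tag{2.2}$$

*In particular ν([−t,t]) ≲ t^{2σ}|ν|.*

*Proof.* The function $f(w)=\big(t+\frac{1-w}{1+w}\big)^{-2\sigma}$ is continuous on the closed disc and has real Taylor coefficients. So only its constant term contributes to Im(e^{−iπσ}∫f(e^{ip})dν). Moreover e^{−iπσ}f(e^{ip}) = (y+it)^{−2σ}, which gives (2.2). The last claim holds because k_t ≳ t^{−2σ} for |y| ≤ t. ∎

For a segment I of a mirror, let Q_I insert Σ dz(e)ψ(e) along I. This operator adds one tail. Its adjoint inserts the same flux, up to a phase, and absorbs a tail.

**Proposition 2.5.** *We have ‖Q_I‖ ≲ |I|^{1−σ}, uniformly in the graph and in the number of other tails.*

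*Proof.* Let q_j be the flux across the j-th edge or rhombus of I, divided by the unit direction of the mirror. By Lemma 2.2, the flux across a rhombus can be inserted on its left sides or on its right sides. So the insertion q_j is its own reflection.

Each q_j is a fixed tangle on one or two edges. For a rhombus, the identity just used shows that q_j\*Bq_j vanishes on ker B. Hence ‖q_j‖ ≲ 1 in both cases.

Let j < k. In ⟨q_jX,q_kX⟩, turn the junction by a right angle so that the two tails lie along the mirror. The picture becomes symmetric, so its value is real. By (2.1), ⟨q_jX,q_kX⟩ ∈ e^{±iπσ}ℝ, with the same sign for all j < k.

Take ‖X‖ = 1 and let I have at most L terms. After possibly replacing p by −p, Lemma 2.4 applies to the measure ‖Σe^{ipj}q_jX‖²dp, whose mass is O(L). Hence some p with |p| ≤ 1/(2L) satisfies ‖Σe^{ipj}q_jX‖ ≲ L^{1−σ}.

Let M be the largest norm of a sum of at most L consecutive q_j. By Abel summation, removing the factors e^{ipj} changes the sum by at most |p|LM ≤ M/2. Thus M ≤ CL^{1−σ} + M/2. ∎

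## 3. A priori bounds

### 3.1. Spins and crossings

Loops are the interfaces of ± spins on the sites, with weight x^e n^k. Here e counts disagreeing edges and k counts clusters. Boundary arcs, called *walls*, carry frozen spins. Two legs that bound a − arc are closed by a chord behind that arc.

As in [6], this measure satisfies the FKG lattice condition. The check works on any graph whose edges lie in triangles. For two sites, k(++) + k(−−) − k(+−) − k(−+) is at least 0 if they are not adjacent, and at least −1 if they are. The same combination for e equals 0 and −2, respectively. Since n ≥ 1 and nx² ≤ 1, the condition follows.

By [6, Theorems 1 and 2], at our value of x an annulus of aspect ratio 2 contains a surrounding loop with probability at least c, under every boundary condition. A loop is bordered by circuits of both colours. Chaining such circuits by FKG and comparing boundary conditions gives the usual estimate.

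**(RSW)** *In an annulus with radii r < R, the components that touch no wall other than a given + wall are crossed by a − path with probability at most C(r/R)^c, whatever the outside configuration.*

Call a + circuit, or a + path between + walls, a *barrier*. Let E be an increasing event, and let ξ and ξ′ be outside configurations. Suppose that under ξ a barrier separates E from the outside with probability at least p. Conditioning on the outermost barrier gives

$$\mathbb P(E\mid\xi)\ge p\,\mathbb P(E\mid\xi').\tag{3.1}$$

### 3.2. Factorization

A *band* is a lattice neighbourhood of a curve that separates the graph into an inside and an outside. The curve has boundedly many pieces, each closed or ending on walls, and the band meets only + walls. Its *complexity* is m = 1 + ∫|dz|/width.

Let Z(ζ,ξ) be the partition function given the inside ζ and the outside ξ. These data consist of planar graphs together with their spins. A *cross ratio* is a quantity

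$$\frac{Z(\zeta,\xi)Z(\zeta',\xi')}{Z(\zeta,\xi')Z(\zeta',\xi)}.$$

Bounds on cross ratios extend to positive combinations of insides and of outsides.

**Lemma 3.1.** *(a) Cross ratios for a band are at most e^{Cm}.*

*(b) Consider an annulus, or an annular sector of angle π/2 or π between two monochrome walls of any colours. If its radii satisfy R ≥ 2r, its cross ratios are at most 1 + C(r/R)^c.*

*Proof.* (a) Split the band into three parallel corridors. Each contains a barrier with conditional probability at least e^{−Cm}. Let Γ₁ be the barrier of the first corridor closest to ζ, and Γ₂ the barrier of the third closest to ξ. No loop crosses a barrier, so up to a factor e^{Cm},

$$Z(\zeta,\xi)=\sum Z_1(\zeta,\Gamma_1)\,Z(\Gamma_1,\Gamma_2)\,Z_2(\Gamma_2,\xi).$$

By FKG and (3.1), the events "Γ₁ is +" and "Γ₂ is +" are independent up to a factor e^{Cm}. Hence Z(Γ₁,Γ₂) is, up to such a factor, a function of Γ₁ times a function of Γ₂. The sum therefore factorizes.

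(b) First take R = 2r. Only walls of opposite colours need an argument. Let E be the event that an interface follows a fixed radial segment in the middle of the sector, with + facing the + wall. By (a) for a closed band around this segment, the probabilities ℙ(E | ζ,ξ) are all comparable. Given E, the middle of the sector consists of a + band, a − band and one fixed strand. The proof of (a) then applies.

For general R, fix ζ and ζ′ and put f(ξ) = Z(ζ′,ξ)/Z(ζ,ξ). If ξ is given outside radius 2Lt, then f(ξ) is the ℙ(· | ζ,ξ)-average of f over the extensions of ξ down to radius t.

For large fixed L, with probability at least 1/2 no interface crosses from t to Lt, apart from the one forced by opposite walls. This follows from (RSW); for opposite walls, first explore the − crossing nearest to the + wall. On this event, f depends only on the spins between t and Lt. The laws of those spins are comparable for all ξ, by the first step. So the oscillation of f shrinks by a factor 1 − c between t and 2Lt. Iterating proves (b). ∎

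We record two consequences. Suppose a mirror splits a graph with + walls into halves X and X′, which are reflections of each other along a band around the mirror. Then

$$\|X\|\,\|X'\|\le e^{Cm}\langle X,X'\rangle .\tag{3.2}$$

If the graph agrees with 𝕋 far away, we close the band up around the modified part of X.

Next, let b and b′ lie on a straight side. Suppose that the half-disc of radius r ≥ 4|b−b′| around b lies in the domain and contains no other leg. Then

$$Z(a,b')/Z(a,b)\le1+C(|b-b'|/r)^c.\tag{3.3}$$

Indeed, the ratio equals 1 if the outside is symmetrized under the colour-reversing reflection that exchanges b and b′. For parallel edges of a zigzag, pass through a neighbouring edge.

### 3.3. The cost of a leg

Let u(r)² = Z(a,b)/Z in a square of side 100r, where a and b lie at distance r in the middle of a side. There are two such functions, for horizontal and for vertical sides. Each leg uses the one for its own side.

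By Lemma 3.1(a) and (3.3), u(2r) ≍ u(r). For the same reasons, two legs at distance r, well inside a half-disc, multiply any partition function with + walls by a factor comparable to u(r)².

**Lemma 3.2.** *(a) In a polygon, let a and b be the centres of disjoint boundary half-discs of radii r and r′. Then Z(a,b) ≤ Cu(r)u(r′)Z, with C independent of the polygon.*

*(b) In a fixed rectilinear geometry scaled by N, let k pairs of legs on horizontal sides bound disjoint − arcs. They multiply the partition function by O(u(N)^{2k}).*

*Proof.* (a) Let s be the boundary colouring that is + from a to b. Let s′ be + on the complementary arc, lengthened by r/100 at a and by r′/100 at b. A colour flip and (3.3) give Z(s′) ≍ Z(s). The colouring s∨s′ is constant, and s∧s′ has two short + arcs. The lattice condition gives

$$Z(s)Z(s')\lesssim Z(s\vee s')\,Z(s\wedge s')\asymp Z^2u(r)^2u(r')^2.$$

(b) Surround each arc by a band. By Lemma 3.1(a) we may replace its outside by a wall, and then (a) applies. ∎

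### 3.4. Moving a wall

**Lemma 3.3.** *Consider a rectangular window of size comparable to N whose left side is a + wall. Open a recess of depth at most ηN in a fixed middle portion of that side, bounded by + sites. This multiplies the partition function by a factor that does not depend on the data ξ outside the window, up to 1 + o(1) as η → 0. The error is uniform in the recess and in large N.*

*Proof.* The reciprocal of the factor is the probability f(ξ) that the recess is entirely +. It is increasing in ξ. It therefore suffices to compare f(+) and f(−) on the other three sides of some smaller window.

Fix a small d > 0. Take a rectangle whose left side is at a variable abscissa tN, with 0 ≤ t ≤ d. Put legs on its top and bottom sides at abscissa 2dN, and let q(t) = Z_t(a,b)/Z_t. By FKG, q is decreasing, and q(0)/q(d) ≤ C(d) by Lemma 3.1(a). So some t satisfies q(t)/q(t+η) = 1 + o(1). Choose the window so that the flat wall is at (t+η)N.

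Let ξ_d be the boundary colouring with these two legs. The probability that the whole collar between t and t+η is + equals f(ξ) times another increasing function of ξ. Hence f(+)/f(ξ_d) ≤ q(t)/q(t+η). Lemma 3.1(b) at the two left corners gives f(ξ_d)/f(−) ≤ 1 + Cd^c. Let η → 0 and then d → 0. ∎

### 3.5. Compactness of the primitive

**Proposition 3.4.** *We have u(r) ≲ r^{−σ}. In a generic polygon, the functions N^{2σ−1}H_N are equicontinuous up to the boundary, away from the special points.*

*Proof.* Let a regular cut split P_N into halves X and X′, with a on the side of X at distance at least dN from the cut. Write X(a) for that half with its leg. Then ‖X(a)‖² is a two-leg partition function in the doubled polygon. Lemma 3.2 gives ‖X(a)‖ ≲ u(dN)‖X‖. By Proposition 2.5 and (3.2), sites z and z′ on the cut satisfy

$$|H(z)-H(z')|\lesssim e^{Cm}\,|z-z'|^{1-\sigma}\,u(dN),\tag{3.4}$$

where m is the complexity of a symmetric band around the cut.

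In the square defining u(N), take a boundary segment of length N at distance N from a. The flux through it is comparable to Nu(N)², since the phases of F dz on it differ by less than π/3. This flux is also a sum of three increments along regular cuts. Hence Nu(N)² ≲ N^{1−σ}u(N). The same argument works when a is on a vertical side. This proves the first claim.

Now let z₀ be a non-special point, either in the interior or on a horizontal side. Vertical sides are treated by exchanging the directions. It suffices to prove a Hölder bound for vertical increments near z₀, since (3.4) controls horizontal increments on nearby regular cuts.

If the vertical cut through z₀ is regular, (3.4) applies. Otherwise it has exactly one special end. Separate that end from z₀ by a regular horizontal cut, and apply Cauchy–Schwarz there. The squared norm of the half containing z₀ is a correlation, in the doubled half, of Q_I and its reflection. Both insertions lie on one vertical cut, which is now regular.

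Apply Cauchy–Schwarz on that cut, with Proposition 2.5 for both operators. If a and its reflection are present, they lie on the same side, and Lemma 3.2(b) with k = 2 bounds their contribution by u(N)². Together with (3.2), this again bounds the increment by C|I|^{1−σ}u(N). ∎

## 4. The observable in the plane

### 4.1. Transfer operators

An *insertion* replaces a bounded part of 𝕋 by a combination of diagrams with at most one free tail. It may also prescribe the parity of the number of lattice strands crossing finitely many rays. This is how colours of walls are imposed. A ray may be rerouted, provided that it does not sweep across a strand end belonging to another insertion.

Once tails are joined, a product of insertions is a combination of planar spin configurations in a bounded region. By Lemma 3.1(b), its weight in a large domain, divided by Z, has a limit ⟨·⟩. The limit is covariant under the symmetries of 𝕋, and Lemma 2.3 and Proposition 2.5 hold for it.

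Insertions below the real axis span Hilbert spaces, with vacuum vector **1**. Downward translations are contractions. By iterated Cauchy–Schwarz, it is enough to check that the correlation of an insertion with its distant reflection stays bounded. Apply Cauchy–Schwarz across a vertical mirror next to both. Each tail is then joined to a nearby tail, and the two resulting local defects can be erased at bounded cost in weight. The same argument works for every mirror.

Translation by −1 is unitary, and translation by −ω is a normal operator whose adjoint is translation by −ω². Their joint spectral resolution represents translation by −z as

$$\lambda^{2\operatorname{Im}z/\sqrt3}\,e^{ip\operatorname{Re}z},\qquad \lambda\in[-1,1],\quad p\in(-\pi,\pi].\tag{4.1}$$

Put T = λ².

**Lemma 4.1.** *On the spectrum, |p| ≤ C log(1/|λ|) and λ ≥ −1 + c.*

*Proof.* Let μ be the spectral measure of an insertion, f(z) the μ-integral of (4.1), and β = λe^{ip/2}.

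For a mirror perpendicular to ω, one step in the direction ω is a contraction. It is positive, because the mirror shifted by half a step is again a mirror. Thus, for z in the cone spanned by ω and ω², and for Re(z/ω) ≥ t + C,

$$f(z+j\omega)=\int_0^1s^{t+j}\,d\mu_z(s),\qquad j\ge0,$$

where the complex measures μ_z have bounded total variation.

Take t = Mk, and expand (1 − β̄^M)^k binomially. For large k this gives

$$\int\big(|\beta|^{2M}|1-\beta^M|^2\big)^k\,d\mu\le C\,2^k\sup_{0\le s\le1}\big(s^M(1-s^M)\big)^k=C\,2^{-k}.$$

Hence |β|^M|1−β^M| ≤ 2^{−1/2} on the support, for every M. Choosing M = ⌈π/(2|arg β|)⌉ makes |1−β^M| ≥ 1. It follows that |arg β| ≤ C log(1/|β|), which implies both claims. ∎

### 4.2. The missing Cauchy–Riemann equation

On a triangle t, the derivative ∂̄H is given by the insertion

$$\Theta(t)=\tfrac13\sum_{e\subset\partial t}dz(e)^2\,\psi(e).$$

**Proposition 4.2.** *For every triangle t below the real axis, Σ_k⟨Θ(t),T^kΘ(t)⟩ < ∞. Consequently |⟨Θ(t)Θ(t′)⟩| ≲ 1/dist(t,t′).*

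*Proof.* The number g(k) = ⟨Θ(t),T^kΘ(t)⟩ ≥ 0 is the correlation of two triangles on a vertical line, with a vertical junction. Rotate the picture by α = −π/3. The coefficients dz² produce a factor e^{4iα}. Turning the junction back to vertical produces e^{−2iσα}, by (2.1).

The rotated triangles have opposite orientations, and their displacement is k(3+i√3)/2 plus a constant. So for k ≥ k₀,

$$e^{-i(4-2\sigma)\pi/3}\,g(k)=\int\chi\cdot\big(\lambda e^{3ip/2}\big)^{k-k_0}\,d\mu .$$

Here μ is the spectral measure of some Θ(t′), and χ is the symbol (4.1) of a fixed translation.

By Lemma 4.1, |χ−1| ≲ 1−|λ|. Also Re 1/(1−w) > 0 for |w| < 1. Multiply the identity by r^{k−k₀} with r < 1, sum over k, and take real parts:

$$\cos\frac{(4-2\sigma)\pi}3\;\sum_{k\ge k_0}r^{k-k_0}g(k)\ge-C.$$

The cosine is negative, so Σg(k) < ∞. Since g is decreasing, g(k) ≲ 1/k. Any two triangles are separated by a lattice line whose distance to each is comparable to their mutual distance. Cauchy–Schwarz across that line gives the last claim. ∎

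**Lemma 4.3.** *Let Y⁻ and Y⁺ be insertions within distance O(N) of the origin, below and above a horizontal strip of width comparable to N. Suppose that exactly one has a free tail. Let H be a primitive of ⟨Y⁺ψY⁻⟩dz in the strip. Assume that, for some numbers M_N:*

1. *‖Y⁺‖‖Y⁻‖ ≲ M_N, for horizontal mirrors at any fixed macroscopic heights inside the strip;*
2. *‖Y⁺Y⁻‖ ≲ M_N, for a vertical mirror to the right of both, at distance O(N).*

*Then N^{σ−1}M_N^{−1}H(N·) is precompact modulo constants, and its limits are holomorphic in the strip.*

*Proof.* A horizontal increment of H is a matrix element of Q_I between translates of Y⁺ and Y⁻. After rescaling it is bounded, by (1) and Proposition 2.5. By (4.1) and Lemma 4.1, these translates extend holomorphically in both coordinates to a macroscopic complex neighbourhood, with bounded norms. The part with λ < 0 is exponentially small. So, for each ℓ, the rescaled increments H(z+ℓ) − H(z) have real-analytic subsequential limits.

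To the right of the vertical mirror, (2) and Proposition 2.5 bound the vertical increments as well. There, Cauchy–Schwarz and Proposition 4.2 give

$$|\bar\partial H|\lesssim M_NN^{-1/2}=o(M_NN^{-\sigma}).$$

Thus the limits are holomorphic far to the right. By real analyticity, H(z+ℓ) − H(z) is holomorphic in the whole strip. Taking ℓ large finishes the proof. ∎

### 4.3. The normalization is not degenerate

**Proposition 4.4.** *If J is a row segment of N edges, then ⟨Q_J**1**, T^N Q_J**1**⟩ ≳ N^{2−2σ}.*

*Proof.* Let μ be the spectral measure of ψ(e) for an edge e of the real axis, and let ν be its p-marginal. By (2.1), ∫e^{ikp}dν = e^{iπσ}g_k for k ≥ 1, where g_k is the two-point function with a horizontal junction. Reflection positivity for vertical mirrors gives g_k ≥ 0. So Lemma 2.4 applies. Moreover, since cos πσ > 0, the Poisson integral of ν is at least |ν| > 0 on the segment (0,1).

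Let D₁ = ψ(e) and D_ω be the fluxes along the sides of directions 1 and ω of the triangle below e. Lemma 2.2 gives (1−e^{ip})D_ω = (1−λe^{ip/2})D₁. The insertion Θ is proportional to D_ω − ωD₁. On the set p ≠ 0, this vector equals

$$i\,\frac{\cos(p/2)-\sqrt3\sin(p/2)-\lambda}{2\sin(p/2)}\;D_1 .$$

By Proposition 4.2, the squared modulus of this multiplier, divided by 1−λ, is μ-integrable. For −1 ≤ p < 0, the numerator is at least 1 − λ + |p|/2. For 0 < p ≤ 1/N and 1−λ ≥ C/N, it is comparable to 1−λ. Hence

$$\int_{p<0}\frac{d\nu}{|p|}<\infty,\qquad \mu\{0<p\le1/N,\ 1-\lambda\ge C/N\}\lesssim\frac1N.\tag{4.2}$$

Put I(t) = ∫_{p≥0}k_t dν. For y < 0 we have |k_t(y) − k₀(y)| ≲ |y|^{−2σ}min(1, t/|y|). So (2.2), (4.2) and dominated convergence give

$$I(t)=I_0+o(t^{1-2\sigma})\qquad(t\to0)$$

for some I₀ ≥ 0.

If I₀ = 0, then ν([0,t]) ≲ t^{2σ}I(t) = o(t). Also ν([−t,0)) = o(t), by (4.2). The Poisson integral of ν would then tend to 0 at the point 1, a contradiction. So I₀ > 0.

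By the upper bound in Lemma 2.4, the range y ≥ Lt contributes O(1/L) to I(t). Therefore ν((0,t]) ≳ t^{2σ}. Since 2σ < 1, the second bound in (4.2) shows that the set {0 < p ≤ 1/N, 1−λ < C/N} has μ-mass at least cN^{−2σ}. Integrating |Σ_{j≤N}e^{ipj}|²λ^{2N} over this set proves the claim. ∎

**Proposition 4.5.** *For horizontal sides, u(N) ≍ N^{−σ}.*

*Proof.* Suppose that u(N) = o(N^{−σ}) along a sequence. Let Y⁻ be a square hole of side εN at the origin, with + walls, normalized so that ⟨Y⁻⟩ = 1. Let Y⁺ = Q_J, where J = [N,2N] + 2√3Ni.

Lemma 4.3 applies to the strip between them, with M_N = N^{1−σ}. For hypothesis (2), note that J and its reflection lie on one row, and use Proposition 2.5 twice on that row. The same estimate and (3.2), for vertical mirrors through the hole, give equicontinuity down to the middle of its top side.

For an edge b in that part of the side, take a vertical mirror through the hole, between b and J. With Lemma 3.2(b), it gives

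$$|\langle Y^+\psi(b)Y^-\rangle|\lesssim u(N)\,M_N=o(N^{-\sigma}M_N).$$

So every limit of the rescaled primitive is constant on a boundary interval, and hence constant.

On the other hand, the increment along J − √3Ni is ⟨T^NQ_J**1**, Q_JY⁻⟩, with the mirror placed at that height. Lemma 3.1(b) gives ‖Y⁻ − **1**‖² ≲ ε^c. For small ε, Propositions 2.5 and 4.4 show that this increment has modulus at least cN^{2−2σ}. This is a contradiction. ∎

## 5. The scaling limit of the observable

Let 𝓗 be a subsequential limit of N^{2σ−1}H_N in a generic polygon P.

### 5.1. Holomorphicity

**Proposition 5.1.** *The function 𝓗 is holomorphic.*

*Proof.* Only finitely many cuts are not regular. By continuity and Morera's theorem, it suffices to work near a point z₀ whose two cuts are regular. Put it at height 0. All lengths below are to be multiplied by N.

For small ρ, the horizontal cuts near z₀ at heights between −3ρ and 3ρ form a rectangle R. By symmetry, assume that a is in the part of P attached below R. Draw R in the plane, and draw the two other parts of P, distorted, just above and below it. Enclose the picture in a rectangular + wall whose vertical sides have thickness η, and put the lattice outside. Call this graph G. Its exterior does not interact with P.

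Define G′ by unfreezing both vertical walls between heights −ρ and ρ, except for + rows spaced ε apart. Each of these wall pieces becomes a ladder. Let H′ be the primitive in R of the correlation of ψ with the leg a in G′, normalized by the weight of G′ without legs. We take N → ∞, then ε → 0, then η → 0.

*Step 1: a ladder acts as a wall.* Each half of a channel between two rungs is blocked by a + path with probability at least 1 − e^{−cη/ε}, under any outside conditioning. So with probability 1 − o(1), all halves are blocked.

Explore from the middle of each channel to the nearest blocking path on either side. The explored region contributes a factor independent of the outside. What remains on each side is a wall with a recess. By Lemma 3.3, replacing the wall by the ladder multiplies the partition function by K(1 + o(1)), where K does not depend on the outside.

*Step 2: H′ is close to H.* Cut G and G′ along a vertical line near z₀. Let X and X′ be their left halves, with the leg if it lies there. The three products ⟨X,X⟩, ⟨X,X′⟩ and ⟨X′,X′⟩ are planar spin partition functions, because a and its reflection lie on one hole. Step 1 applies to each of them and gives

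$$\|K^{-1}X'-X\|=o(1)\,\|X\|.$$

The same holds for the right halves. By Proposition 2.5, (3.2) and Lemma 3.2, the increments of H′ − H along vertical segments I are o(1)|I|^{1−σ}N^{−σ}.

Repeat the argument with the horizontal mirror at height −2ρ, which has both ladders on the side without the leg. We conclude that N^{2σ−1}(H′ − H) → 0 near z₀, modulo constants.

*Step 3: the limits of H′ are holomorphic.* Fix ε and η. The horizontal strip between two consecutive rungs is unobstructed across the whole plane. Let Y⁻ and Y⁺ be the parts of G′ below and above it. We check the hypotheses of Lemma 4.3 with M_N = N^{−σ}⟨G′⟩.

Colours can be ignored in these upper bounds. Parity conditions are bounded sums of products of conditions on the two sides of any mirror, and all colourings of the separated walls have comparable weights by Lemma 3.1(a). Without the leg, the required estimates therefore follow from that lemma.

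With the leg, each squared norm is a correlation of a and its reflection, which now lie on different holes. Apply Cauchy–Schwarz once more, across a perpendicular mirror that meets these holes. For hypothesis (1), use the vertical line through z₀. For hypothesis (2), use the horizontal line at height −2ρ. Both legs are on the same side of this mirror. Doubling that side gives four legs that bound two boundary arcs. By Lemma 3.2(b) and (3.2), the legs multiply the original squared norm by O(u(N)²), as required.

So the limits of N^{2σ−1}H′ are holomorphic between the rungs. By Step 2 they are continuous near z₀, and hence holomorphic there. Finally, 𝓗 is a uniform limit of these functions. ∎

### 5.2. The boundary value problem

*Proof of Theorem 2.1.* At a boundary edge b, the turning W is deterministic, so F(b) = e^{−iσW}Z(a,b)/Z. On a horizontal side, the phase is constant. On a vertical side, F dz alternates between two phases placed symmetrically about their mean, and by (3.3) the two kinds of edge have asymptotically equal weights.

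Thus 𝓗 maps each side into a line and extends across it by reflection. On the boundary, arg 𝓗′ is −σ times the turning of the tangent, plus a constant. The same is true of arg (φ′)^σ. Hence, after multiplication by a constant,

$$\mathcal R=\mathcal H'/(\varphi')^{\sigma}$$

is real on the boundary. As a function of φ, it extends to the sphere minus the images of the special points.

We claim that 𝓗 grows at most polynomially at those points. A point at distance r from a special point lies on a cut that stays at distance cr from all special points. So (3.4) gives |𝓗| ≤ e^{C/r}. Along the boundary, Lemma 3.2(a) gives

$$|\mathcal H'|\lesssim r^{-\sigma}\ \text{ near a corner},\qquad|\mathcal H'|\lesssim r^{-2\sigma}\ \text{ near }a.\tag{5.1}$$

At a corner of angle π/2, the claim follows from the Phragmén–Lindelöf principle.

At a corner of angle 3π/2, or at a, consider the two sectors of angle π/3 next to the boundary. In these sectors use cuts perpendicular to the adjacent side. They have complexity O(log(1/r)), so (3.4) gives a polynomial bound. The remaining sector has angle less than π, and Phragmén–Lindelöf applies again.

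The singularities of 𝓡 are therefore at most poles. At a corner v of angle θ we have |φ′| ≍ r^{π/θ−1}. So (5.1) gives |𝓡| ≲ |φ − φ(v)|^{−σ} along the boundary, which excludes a pole. At a we have |φ′| ≍ r^{−2}, so 𝓡 is bounded along the boundary. Thus 𝓡 is constant.

The constant is non-zero, because |F(b)| ≍ u(N)² ≍ N^{−2σ} at points b near a, by Proposition 4.5. Finally, (3.3) upgrades convergence of the boundary fluxes to N^{2σ}F(b) → 𝓗′(b) on horizontal sides. The constant cancels in both ratios, and the theorem follows. ∎

## 6. Determining the law of the interface from the observable

### 6.1. Rough domains

Let Ω\* be a rectilinear Jordan domain, and let J be a closed segment inside one of its horizontal sides. Let b and b′ be interior points of J.

**Proposition 6.1.** *Let D_δ ⊂ Ω\* be discrete domains that agree with Ω\* in a fixed neighbourhood of J. Suppose that (D_δ,a_δ) → (D,a) in the Carathéodory sense, where a is a prime end outside J. Let φ map D onto the half-plane with φ(a) = ∞. Then*

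$$\varrho(D_\delta):=\frac{Z(D_\delta;a_\delta,b')}{Z(D_\delta;a_\delta,b)}\longrightarrow\Big|\frac{\varphi'(b')}{\varphi'(b)}\Big|^\sigma .$$

*Proof.* Choose the colours so that the segment between b and b′ is + in the numerator. By FKG, freezing sites to + increases ϱ, and so does unfreezing − sites. We prove the upper bound. The lower bound is symmetric.

*A comparison polygon.* Fix an accessible prime end a′ of the − arc close to a, and a curve β in D that ends there. Let U be the main component of the union of those closed squares of an η-grid that lie in D ∪ J. Follow ∂U from the − end of J to the first exit point of β.

Each grid edge on this arc borders a square that meets the complement of D. Join the midpoint of the edge to the nearest such point in that square. These segments do not cross, and for small η they land on the − arc. Add to U thin rectilinear fingers along them, ending in tiny squares s₁,…,s_k at distance r from the landing points. These squares divide the arc of ∂U into pieces c₁,…,c_k of diameter O(η).

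Modify D_δ in three steps.

1. Freeze to − each s_j, together with a path of length O(r) joining it to ∂D_δ. By (RSW) and (3.1), with colours reversed, this changes ϱ by a factor that tends to 1 as r → 0 with η fixed.
2. Freeze to + the rest of ∂U∖J. The relevant domain is now U with one pocket attached along each c_j. All walls of the pockets are −.
3. Enlarge each pocket to its own copy of Ω\*∖(U ∪ s₁ ∪ … ∪ s_k), with − walls.

The last two steps increase ϱ. The result is the discretization of an immersed polygon P that does not depend on δ, with its marked point on s_k. Move the marked point along s_k towards the − arc, onto a horizontal side. Then move + sides slightly inward and − sides slightly outward to make P generic. These moves also increase ϱ, and Theorem 2.1 applies to P.

*The conformal map of P.* Let η → 0, with r small in terms of η. Let Φ_P map P onto the unit disc, normalized at a fixed point of D. Let f_P be its inverse followed by the projection to the plane. The maps f_P are bounded and locally injective. Along a subsequence, Φ_P → Φ on D and f_P → f, with f∘Φ = id.

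Suppose that Φ is not onto, and let w be a point of ∂Φ(D) inside the disc. Then f(w) ∈ ∂D. By Hurwitz's theorem, a disc of fixed radius around f(w) lifts to P, and the lift meets U close to its centre. The lift therefore meets some c_j close to its centre. It then contains the endpoints of c_j, which is impossible because they lie on ∂P. So Φ is the Riemann map of D. By reflection, the derivatives at b and b′ converge.

A curve in P whose projection has small diameter has a small image under Φ_P. Otherwise the two-constants theorem would make f constant. Applied to the final part of β and the last finger, this shows that the image of the marked point tends to Φ(a′). Letting a′ → a proves the upper bound. ∎

### 6.2. The proof of Theorem 1.1

*Compactness.* Stop the interface at any stopping time, and consider an annulus. A component of the annulus in the remaining domain that does not separate the tip from b has walls of one colour. By (RSW), the interface crosses such a component with probability at most C(r/R)^c.

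This is Condition G of [16]. By the main theorem of that paper, the curves are tight, their subsequential limits are Loewner curves, and the driving functions converge along with them.

*A flat target.* Assume first that ∂Ω and ∂Ω_δ are horizontal near b, and take b′ close to b. Summing over the two possible next steps shows that

$$\frac{Z(\Omega_\delta\setminus\gamma[0,k];\gamma_k,b')}{Z(\Omega_\delta\setminus\gamma[0,k];\gamma_k,b)}$$

is a martingale until γ approaches the segment [b,b′]. It is bounded, by (3.3).

Map (Ω,a,b) to (ℍ,0,∞), and let y be the image of b′. Let g_t and W_t be the Loewner maps and the driving function of a limit curve. Stop when t + |W_t| reaches a fixed level.

Proposition 6.1 holds along every convergent sequence of slit domains, so the convergence is uniform up to this time. As in [3], the martingale property passes to the limit. Hence, for all large y,

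$$\Big(\frac{y^2g_t'(y)}{(g_t(y)-W_t)^2}\Big)^{\sigma}=1+\frac{2\sigma W_t}{y}+\frac{\sigma\big((1+2\sigma)W_t^2-6t\big)}{y^2}+O(y^{-3})$$

is a martingale, with a uniform error term. So W_t and W_t² − κt are continuous local martingales. By Lévy's theorem, W is √κ times a Brownian motion.

*A general target.* Attach a small bump with a flat horizontal end to the − arc near b, and move b to that end. This only unfreezes − sites and adds + walls, so the spins increase stochastically. A bump on the + arc decreases them.

In a monotone coupling, the original interface lies between the two modified interfaces, away from b. These converge to SLE(κ) in their respective domains. As the bumps shrink, the two limits are ordered and have the same law, so they coincide.

Every limit of the original interface is therefore contained in the trace of an SLE(κ). That trace is simple and the limit is a Loewner curve, so the two curves agree. ∎
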